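# Closed geodesics and genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a closing and connecting lemma for geodesic flows in the $C^2$ topology on Riemannian metrics, in every dimension $n\ge3$. It follows that the geodesic flow of a $C^2$-generic metric is transitive and has dense periodic orbits.

**Résumé.** En dimension $n\geq 3$, toute métrique riemannienne est $C^2$-approchée par des métriques ayant une géodésique fermée arbitrairement dense dans le fibré unitaire. Le flot géodésique d'une métrique $C^2$-générique est donc transitif.

**Contents.** 1. Introduction. 2. Tiled sections and the perturbation lemma. 3. Existence of a sparse closed chain. 4. Dense closed geodesics: proof of Theorem 1.1. 5. Consequences. A. The acceleration lemma.

## 1. Introduction

### 1.1 Recurrence of generic geodesic flows

#### 1.1.1 Closing and connecting orbits

Almost every orbit of a conservative system on a compact space is recurrent. Two questions follow. Are the periodic orbits of a typical system dense? Does a typical system have a dense orbit?

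In the $C^1$ topology, perturbation lemmas answer both.

- The closing lemma of Pugh [Pu], extended to Hamiltonian systems by Pugh and Robinson [PR], gives the density of periodic orbits.
- Building on Hayashi's connecting lemma [Ha], Bonatti and Crovisier [BC] turned pseudo-orbits with arbitrarily many jumps into orbits. They deduced that generic conservative diffeomorphisms are transitive. Symplectic and Hamiltonian versions are in [ABC, BFRV].

These proofs rely on perturbations supported in small regions of phase space.

#### 1.1.2 The case of geodesic flows

A Riemannian metric admits no such perturbation: changing it in a ball deflects geodesics that cross the ball in all directions. The closing problem for metrics was left open in [PR, §10]. Rifford [Ri] solved it for $C^1$-small perturbations of the metric, which are only $C^0$-small for the vector field. He conjectured the same statement in the $C^2$ topology, the counterpart of Pugh's lemma. The closing and connecting problems for $C^2$ metrics are both recorded as open in [XZ].

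More is known in special situations. On a surface with a $C^\infty$-generic metric, Irie [Ir] proved that closed geodesics are dense in the surface itself. Xue [Xu] obtained asymptotic density of periodic orbits near flat tori. Burns and Weiss [BW] constructed metrics near the round sphere with a nearly dense orbit. Transitive examples with conjugate points have been built on particular manifolds; see [BGR, JPR] for recent ones.

In this article we solve the $C^2$ closing and connecting problems on every closed manifold of dimension at least three.

### 1.2 Precise statement of the results

#### 1.2.1 The closing and connecting lemma

Let $M$ be a closed connected manifold of dimension $n\geq3$. We identify the unit tangent bundles of all metrics with the bundle $\pi\colon SM\to M$ of oriented directions, on which we fix a Riemannian distance. A geodesic is *$\varepsilon$-dense* if its directions form an $\varepsilon$-dense subset of $SM$.

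A metric is *bumpy* if all its closed geodesics, iterates included, are non-degenerate. Smooth bumpy metrics are dense in the $C^2$ topology [Ab, An].

**Theorem 1.1.** *Let $g$ be a smooth bumpy metric on $M$ and let $\varepsilon>0$. There is $u\in C^\infty(M)$ with $\|u\|_{C^2}<\varepsilon$ such that $e^{2u}g$ has an $\varepsilon$-dense closed geodesic.*

**Corollary 1.2.** *Let $g$ be any $C^2$ metric on $M$, and let $v_1,\dots,v_m\in SM$ have distinct foot points. There are smooth metrics, arbitrarily $C^2$-close to $g$, for which $v_1,\dots,v_m$ lie on one periodic orbit of the geodesic flow.*

The case $m=1$ is Rifford's conjecture in dimension $n\ge3$.

#### 1.2.2 Generic metrics

**Theorem 1.3.** *There is a residual set $\mathcal G$ in the space of $C^2$ metrics on $M$ such that each $g\in\mathcal G$ has an $\varepsilon$-dense closed geodesic for every $\varepsilon>0$. In particular, for $g\in\mathcal G$:*

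1. *the periodic orbits of the geodesic flow are dense in $SM$;*
2. *the geodesic flow is transitive.*

**Corollary 1.4.** *Every closed connected manifold of dimension at least three carries a $C^2$ metric with transitive geodesic flow. On $S^n$ its sectional curvatures can be taken arbitrarily close to $1$.*

### 1.3 Open problems

**Problem 1.** Does Theorem 1.1 hold in a $C^r$ topology with $r>2$? Does it hold on surfaces? *Our proof uses $n\geq3$ in an essential way in Lemma 3.10.*

**Problem 2.** For a $C^2$-generic metric, is $SM$ a single homoclinic class? Is the Liouville measure ergodic?

### 1.4 Presentation of the article

#### 1.4.1 Idea of the proof of Theorem 1.1

We follow the scheme of Bonatti and Crovisier. The space of orbits is covered by disjoint tiled cubes, and pseudo-orbits may jump at each passage through a tile. They are then cut and reassembled at common tiles until all the jumps can be removed by perturbations with disjoint supports.

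For a metric, the supports must be disjoint in $M$. A jump of size $\sigma$ can be removed, at a $C^2$ cost of order $1/K$, inside a tube of radius $K\sigma$ around a geodesic arc. Half of this tube suffices. So we need a pseudo-orbit in which each arc stays away from all the others for half of its length.

Two points determine a short geodesic. Hence $q$ arcs can obstruct only about $q^2$ tiles. The cubes have dimension $D=2n-2\geq4$. If a random pseudo-orbit spreads over nearly $q^D$ tiles in $q$ steps, its next $q$ steps hit the obstructed tiles with probability about $q^{3-D}$.

Rare obstructions still occur along a very long pseudo-orbit, and all of them must be removed. We therefore treat a whole measure of pseudo-orbits at once. Where [BC] takes a shortcut, we exchange the futures of pseudo-orbits passing through the same tile. This loses no mass, so it can be repeated at every scale.

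#### 1.4.2 Organization of this article

Section 2 contains the perturbation lemma. Section 3 is purely combinatorial and produces the pseudo-orbit; one of its lemmas is proved in Appendix A. Section 4 proves Theorem 1.1, and Section 5 derives the other statements.

#### 1.4.3 Sources of the methods

Besides [BC], we borrow several ideas. Steering a geodesic by a conformal factor that spares other arcs comes from [Ri, FR]. Counting lines by pairs of points is classical in the Kakeya problem. The use of non-reversible motion to beat diffusion is familiar from lifted Markov chains [CLP]. Appendix A adapts the idea of Khandekar, Rao and Vazirani [KRV] of obtaining expansion from single-commodity flows and random projections; see [ALLS] for small sets. The passage from expansion to pointwise bounds follows Nash [Na].

## 2. Tiled sections and the perturbation lemma

Fix a smooth metric $g$ with geodesic flow $\varphi_s$. Put $D=2n-2$, and fix $R>0$ smaller than one hundredth of the injectivity radius.

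### 2.1 Cubes covering the space of orbits

A *cube of side $a$* is an embedded copy of $[0,a]^D$ in $SM$, transverse to the flow, with coordinates $y$ in which the Liouville measure of a flow box reads $ds\,dy$. The next lemma plays the role of the topological tower of [BC].

**Lemma 2.1.** *There are pairwise disjoint cubes $Q_1,\dots,Q_N$ of the same side $a_0$ whose interiors meet every open orbit segment of length $R/2$.*

**Proof.** On a small transversal, changing one coordinate makes the induced density equal to $1$. Choose finitely many such transversals $S_j$, compact sets $S'_j\subset S_j$ and numbers $r_j<R/20$ such that the flow embeds $(-r_j,r_j)\times S_j$ and the sets $\varphi_{(-r_j,r_j)}(S'_j)$ cover $SM$.

We treat the $S_j$ in turn. For $y\in S'_j$, the arc $\varphi_{[-r_j,r_j]}(y)$ meets the cubes already built finitely many times. So a small cube of $S_j$ around $y$ misses them once it is pushed along the flow by any time in some open subinterval of $(-r_j,r_j)$. Cover $S'_j$ by the interiors of finitely many such cubes and push them by distinct times.

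We obtain disjoint cubes whose interiors meet every arc $\varphi_{(-R/10,R/10)}(v)$. By compactness, suitable compact subsets of these interiors do too. Cover those subsets by interiors of subcubes of a common side, and push the subcubes by distinct very small times. ∎

The first return map $f$ to $\bigcup Q_j$ is a bijection preserving Lebesgue measure. Its return time lies in $[3\tau,R/2]$ for some $\tau>0$.

Let $L=2^p$. Cut each cube into $L^D$ *tiles* of side $\sigma=a_0/L$, and let $V$ be the set of tiles. Write $x\sim y$ if the tiles are equal or share a face. The matrix
$$F(x,y)=\frac{\mathrm{Leb}(x\cap f^{-1}y)+\mathrm{Leb}(x\cap f^{-2}y)}{2\sigma^D}$$
is doubly stochastic. For a power of two $q\le L$, let $E_q$ average functions on $V$ over the dyadic subcubes with $q$ tiles on a side.

**Lemma 2.2.** *There is $\zeta\in(0,1)$, independent of $L$, such that $\|E_LFE_Lb\|_{\ell^2}\le(1-\zeta)\|b\|_{\ell^2}$ whenever $\sum b=0$.*

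**Proof.** The operator acts on the finite-dimensional space of functions constant on each cube, and does not depend on $L$ there. Suppose it preserves the norm of such a function $b$. Then $b\circ f=b\circ f^2$, so $b\circ f=b$ almost everywhere.

If one orbit meets the interiors of two cubes, an open set of orbits does, so $b$ takes the same value on both. The saturations of the interiors form an open cover of the connected space $SM$. Hence $b$ is constant. ∎

### 2.2 Turning a chain into a geodesic

A *chain* is a sequence $(x_t)$ of tiles such that, for each $t$, there are $y\sim x_t$ and $y'\sim x_{t+1}$ with $F(y,y')>0$. It is *closed* if it is indexed by a finite cyclic group.

Given a closed chain, choose for each $t$ a vector $v_t$ in a tile $y\sim x_t$ and a time $\tau_t\in[3\tau,R]$ such that $v'_{t+1}=\varphi_{\tau_t}(v_t)$ lies in a tile $y'\sim x_{t+1}$. Then $d(v_t,v'_t)=O(\sigma)$. The arcs $c_t(s)=\pi\varphi_s(v_t)$, $0\le s\le\tau_t$, are the *strands* of the chain.

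For $K\geq1$ put $\rho=K\sigma$. The *shadow* of $t'$ on $t$ is
$$\mathrm{Sh}(t,t')=\{s\in[\tau,2\tau]:\ d(c_t(s),c_{t'}([0,\tau_{t'}]))\le\rho\}.$$

**Proposition 2.3.** *There are constants $K_0,C_0$ such that the following holds for $K\geq K_0$ and all $L$ large in terms of $K$. Suppose a closed chain satisfies*
$$\mathrm{Leb}\Big(\bigcup_{t'\ne t}\mathrm{Sh}(t,t')\Big)\le\tau/2\quad\text{for all }t.$$
*Then there is a smooth $u$ with $\|u\|_{C^2}\le C_0/K$ such that all the $v'_t$ lie on one periodic orbit of the geodesic flow of $e^{2u}g$.*

**Proof.** The constants below do not depend on $K$, $L$ or the chain. Fix $t$ and use Fermi coordinates $(s,y)\in\mathbb R\times\mathbb R^{n-1}$ along the geodesic carrying $c_t$. Let $\mathcal L(s,y,y')$ be the length of the vector $(1,y')$. A graph $y(s)$ satisfying
$$\frac d{ds}\mathcal L_{y'}-\mathcal L_y=\mathcal L\,w(s)\tag{2.1}$$
is a reparametrized geodesic of $e^{2u}g$ as soon as $u=0$ and $\partial_yu=w$ along it. The linearization of (2.1) at $y=0$, $w=0$ is the Jacobi equation with right-hand side $w$.

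Let $G$ be the set of $s\in[\tau+\rho,2\tau-\rho]$ lying in no shadow $\mathrm{Sh}(t,t')$, $t'\neq t$. Let $\chi$ be the convolution of $1_G$ with a mollifier of radius $\rho/20$. Then $0\le\chi\le1$, $\int\chi\geq\tau/3$ and $|\chi^{(j)}|\le C\rho^{-j}$ for $j\le2$.

For a small normal Jacobi field $Y$, solve (2.1) backwards with $w=\chi Y$ and $y(2\tau)=y'(2\tau)=0$. Put $\Phi(Y)=(y(\tau),y'(\tau))$. This map is uniformly $C^2$ near $0$, since its derivatives involve no derivative of $\chi$. The linearized solution satisfies
$$\langle y,Y'\rangle(\tau)-\langle y',Y\rangle(\tau)=\int\chi|Y|^2\geq c\|Y\|^2 .$$
The inequality holds by compactness (weak-$*$ in $\chi$), because a non-zero Jacobi field has isolated zeros. So $D\Phi(0)$ has a uniformly bounded inverse.

By the inverse function theorem there is $Y=O(\sigma)$ whose solution $y_t$ matches the geodesic of $v'_t$ at $s=\tau$. Let $\alpha_t$ follow that geodesic, then the graph of $y_t$, then $c_t$. This smooth arc starts with velocity $v'_t$, ends with velocity $v'_{t+1}$, and stays within $C\sigma$ of the strand $c_t$. Take $K_0\geq20C$.

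Fix a bump function $\psi$, equal to $1$ near $0$ and supported in the ball of radius $1/20$. Set
$$u_t(s,y)=\psi\Big(\frac{y-y_t(s)}\rho\Big)\,\langle w(s),y-y_t(s)\rangle .$$
Since $|w^{(j)}|\le C\sigma\rho^{-j}$ and $\|y_t\|_{C^2}=O(\sigma)$, we have $\|u_t\|_{C^2}\le C_0\sigma/\rho$.

The support of $u_t$ lies within $\rho/4$ of $c_t(G)$, hence farther than $3\rho/4$ from every other strand. It therefore misses $\alpha_{t'}$ and the support of $u_{t'}$ for $t'\ne t$. With $u=\sum u_t$, the arcs $\alpha_t$ form a closed geodesic of $e^{2u}g$. ∎

## 3. Existence of a sparse closed chain

### 3.1 Statement of the result

In this section $p$ is a perfect square, $L=2^p$, and $V$ consists of $N$ copies of $\{1,\dots,L\}^D$, with $D=2n-2\geq4$. The matrix $F$ is any doubly stochastic matrix on $V$, and chains are defined as above.

To each $x\in V$ is attached a set $T_x$ in a space with a measure $\mathfrak m$. For a set or sequence $X$ of tiles, put $T_X=\bigcup_{x\in X}T_x$. We assume:

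- **(H1)** The conclusion of Lemma 2.2 holds, with constant $\zeta$.
- **(H2)** $\mathfrak m(T_x)\le C_1$ for all $x$. For all $X\subset V$ and $0<\lambda\le1$,
$$\#\{x:\ \mathfrak m(T_x\cap T_X)\geq\lambda\}\le C_1(\#X)^2\lambda^{-n}.$$

**Theorem 3.1.** *Given $n,N,\zeta,C_1$, an integer $m\geq2$ and $\theta,\eta>0$, there is $N_0$ with the following property for all large $p$. Let $U_1,\dots,U_m,Z\subset V$ satisfy $\#U_j\geq\theta\,\#V$ and $\#Z\le L$. Then some closed chain $(x_t)$ meets every $U_j$, avoids $Z$, and satisfies*
$$\mathfrak m\Big(T_{x_t}\cap\bigcup_{d(t,t')>N_0}T_{x_{t'}}\Big)\le\eta\quad\text{for all }t,$$
*where $d$ is the cyclic distance.*

We fix $\gamma=1/(10n)$, $\delta=\gamma/7$ and $\kappa=1.01$. An integer $i_0\geq2$, depending only on $n$, will be determined by the numerical recursion (3.5).

### 3.2 Regular measures and constraints

A *dyadic interval* is a set of integer times $I=[j2^l,(j+1)2^l]$, endpoints included, of length $|I|=2^l\geq1$. We only use lengths at most $2^{p+4D\sqrt p}$. A *window* is a dyadic interval or a single time.

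A *measure on* a window is a non-negative measure $\mu$ on the finite set of chains indexed by that window. Its *marginals* are the functions $x\mapsto\mu(x_t=x)$. Measures are not normalized: the Markov chain $F$, started from counting measure, has all marginals equal to $1$.

**Definition 3.2.** A measure $\mu$ is *regular* if its marginals take values in $[1/2,3/2]$ and
$$\mu(x_t=x,\ x_I=\omega)\le\Big(\frac{|H|}{|J|}\Big)^2\Lambda_i\,\mu(x_I=\omega),\qquad\Lambda_i=2^{-Di^2+3Di},\tag{3.1}$$
for all $x,\omega$, in the following situation. The dyadic interval $H$ lies in the domain of $\mu$ and contains the time $t$ and the window $I$. The dyadic interval $J$ lies between $t$ and $I$, common endpoints being allowed, and $|J|=2^{i^2}$ with $i_0<i\le\sqrt p$.

Regular measures form a compact convex set, and their restrictions to windows are regular. All our definitions are symmetric under time reversal, which replaces $F$ by its transpose.

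**Lemma 3.3.** *Let $\mu$ be regular, and let $t$ and $I$ lie in a dyadic interval $H$, at distance at least $d$ from each other. Then*
$$\mu(x_t=x,\ x_I=\omega)\le(|H|/d)^2\,d^{-D+o(1)}\,\mu(x_I=\omega),$$
*where $o(1)\to0$ as $d\to\infty$, at a rate depending only on $n$.*

**Proof.** Take the largest $i\le\sqrt p$ with $2^{i^2+1}\le d$. A dyadic interval of length $2^{i^2}$ fits between $t$ and $I$, and $d=2^{i^2+O(i)}$. Apply (3.1). ∎

A *constraint* on a dyadic interval $H$ consists of two windows $I,I'\subset H$, with *gap* $\Delta=\min I'-\max I>0$, and a set $B\subset V^I\times V^{I'}$. Its *type* $e\in\{0,1,2\}$ is the number of its windows that are single times. We require such windows to be endpoints of $H$, and we require $|I|,|I'|\le2^e\Delta$.

The constraint *straddles* the times in $[\max I,\min I']$. A measure *avoids* it if $(x_I,x_{I'})\notin B$ for every chain in its support. Its *degree* is the supremum of the numbers
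$$\nu'\{\omega':(\omega,\omega')\in B\}\quad\text{and}\quad\nu\{\omega:(\omega,\omega')\in B\},$$
over all values of the fixed argument and all regular measures $\nu'$ on $I'$ and $\nu$ on $I$.

**Definition 3.4.** A family of constraints is *$\epsilon$-light* if each member satisfies $\deg B\le\Delta^{D-(6-2e)\delta}$ and, for every time $t$,
$$\sum_{B\text{ straddling }t}2^{-e}\Delta^{-\delta}\le\epsilon .$$

We say *light* for $\epsilon_0$-light, with $\epsilon_0=\epsilon_0(n)$ chosen as follows. First, $4\epsilon_0\le1/202$. Next, all gaps in a light family are at least $(4\epsilon_0)^{-1/\delta}$. We make them so large that $\Delta>2^{i_0^2}$, that $\Delta^\delta\geq3\cdot2^D$, and that (3.2) below holds.

Let $H^-,H^+$ be the halves of $H$, with common time $t_0$. A constraint *crosses* if $I\subset H^-$ and $I'\subset H^+$. One of its windows is *far* if its distance from $t_0$ is at least $\Delta/2$. At least one window is far.

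Suppose $B$ belongs to a light family and $I'$ is far. For every regular $\mu^+$ on $H^+$ and all $\omega,z$,
$$\mu^+\big((\omega,x_{I'})\in B\mid x_{t_0}=z\big)\le\Delta^{-\delta}.\tag{3.2}$$
Indeed, $t_0$ and $I'$ lie in a dyadic subinterval of $H^+$ of length at most $10\Delta$. By Lemma 3.3 the left side is at most $\Delta^{-D+o(1)}\deg B\le\Delta^{-2\delta+o(1)}$. The symmetric estimate holds when $I$ is far.

### 3.3 A gluing lemma

**Lemma 3.5.** *Let $\alpha,\alpha'$ be probability measures on finite sets. Let $B$ be a subset of the product all of whose rows and columns have measure at most $1/202$. Then $\alpha$ and $\alpha'$ have a coupling that vanishes on $B$ and is at most $\kappa\,\alpha\otimes\alpha'$.*

**Proof.** By the max-flow min-cut theorem, it suffices to prove
$$\kappa\,(\alpha\otimes\alpha')((A\times A')\setminus B)\geq a+a'-1,$$
where $a=\alpha(A)$ and $a'=\alpha'(A')$. We may assume $a'\geq a$ and $a'>1/2$. The left side is then at least $\kappa a(a'-1/202)\geq aa'\geq a+a'-1$. ∎

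Let $\mu^\pm$ be measures on $H^\pm$ with the same positive marginal $h$ at $t_0$. Their *concatenation* $\mu^-*\mu^+$ gives mass $\mu^-(\omega^-)\mu^+(\omega^+)/h(z)$ to a pair of chains meeting at $z$. A *gluing* of $\mu^\pm$ is a measure $\mu\le\kappa\,\mu^-*\mu^+$ whose restrictions to $H^\pm$ are exactly $\mu^\pm$.

A compact convex set of regular measures, all with the same marginals, is *rich* if every light family is avoided by one of its elements.

**Proposition 3.6 (Gluing lemma).** *Let $\mathcal M^\pm$ be rich sets on $H^\pm$ with the same marginal at $t_0$. Every light family on $H$ is avoided by a gluing of some $\mu^-\in\mathcal M^-$ and $\mu^+\in\mathcal M^+$. This gluing satisfies all the conditions of regularity, except possibly (3.1) with $J=H$.*

**Proof.** *Anticipating the other half.* Fix $\mu^+\in\mathcal M^+$. Consider a crossing constraint $B$ whose window $I'$ is not far. Then $I$ is far. Also $I'$ is not a single time, since the right endpoint of $H$ is far. Define a constraint on $H^-$, with windows $I$ and $\{t_0\}$, by
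$$B'=\big\{(\omega,z):\ \mu^+\big((\omega,x_{I'})\in B\mid x_{t_0}=z\big)>\Delta^{-\delta}\big\}.$$
It has type $e+1$ and gap $\Delta'\in[\Delta/2,\Delta]$.

For fixed $\omega$, at most $2\Delta^\delta\deg B$ tiles $z$ satisfy $(\omega,z)\in B'$. For fixed $z$, Markov's inequality and Fubini's theorem bound any regular measure of the corresponding set of $\omega$ by $\Delta^\delta\deg B$. Hence
$$\deg B'\le3\Delta^\delta\deg B\le(\Delta/2)^{D-(4-2e)\delta}.$$
Moreover $2^{-e-1}\Delta'^{-\delta}\le2^{-e}\Delta^{-\delta}$, and $B'$ straddles only times that $B$ straddles. So the constraints $B'$, together with the original constraints contained in $H^-$, form a light family $\mathcal B^-(\mu^+)$. Define $\mathcal B^+(\mu^-)$ symmetrically.

*Choosing the halves.* Associate with $(\mu^-,\mu^+)$ the set of pairs in $\mathcal M^-\times\mathcal M^+$ that avoid $\mathcal B^-(\mu^+)$ and $\mathcal B^+(\mu^-)$ respectively. This set is non-empty and convex. The correspondence has closed graph: a chain in the support of a limit measure is eventually in the supports of the approximating measures, and avoidance of $B'$ is a non-strict inequality. Kakutani's theorem gives a fixed point $(\mu^-,\mu^+)$.

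*Coupling them.* Condition both measures on $x_{t_0}=z$, and fix a left chain in the support. A random right chain violates a given crossing constraint with probability at most $\Delta^{-\delta}$. This is (3.2) if $I'$ is far, and follows from the avoidance of $B'$ otherwise. The total probability of a violation is at most $4\epsilon_0\le1/202$. The same holds with the sides exchanged. Applying Lemma 3.5 for each $z$ gives the gluing $\mu$.

*Regularity.* The only new cases of (3.1) concern the whole interval $H$. Suppose $J\neq H$, so that $J$ lies in one half. If $t$ and $I$ lie in one half, the bound is inherited. Otherwise assume $t\in H^-$ and $I\subset H^+$. Then
$$\mu(x_t=x,x_I=\omega)\le\kappa\sum_z\frac{\mu^-(x_t=x,x_{t_0}=z)\ \mu^+(x_{t_0}=z,x_I=\omega)}{h(z)}.$$
Apply (3.1) in the half containing $J$ and sum over $z$. The right side is at most $3\kappa(|H|/2|J|)^2\Lambda_i\,\mu(x_I=\omega)$, and $3\kappa\le4$. ∎

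We record the effect of gluing on the endpoints. For a measure $\mu$ on $[0,q]$ put
$$Pb(x)=\mathbb E_\mu[b(x_q)\mid x_0=x],\qquad\mathcal D_\mu(a,b)=\int|a(x_0)-b(x_q)|^2\,d\mu .$$
The norms $\|\cdot\|_1,\|\cdot\|_2$ refer to the appropriate marginal. Thus $\min_a\mathcal D_\mu(a,b)=\|b\|_2^2-\|Pb\|_2^2$. A gluing satisfies
$$P\le\kappa P^-P^+\ \text{ entrywise},\qquad\mathcal D_\mu\geq(2-\kappa)\,\mathcal D_{\mu^-*\mu^+}.\tag{3.3}$$
For the second inequality, write $\mu=\kappa\,\mu^-*\mu^+-(\kappa-1)\tilde\mu$. The measure $\tilde\mu$ also has restrictions $\mu^\pm$. Conditioning on $x_{t_0}$ and using $\mathrm{Var}(a-b)\le2\,\mathrm{Var}\,a+2\,\mathrm{Var}\,b$ gives $\mathcal D_{\tilde\mu}\le2\mathcal D_{\mu^-*\mu^+}$.

### 3.4 An acceleration lemma

A random walk spreads only over a distance $\sqrt q$ in $q$ steps, which is too slow for (3.1). We gain speed by prescribing the marginals.

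A *plan* of length $q$ is a sequence $r=(r_0,\dots,r_q)$ of functions on $V$ such that both $1+r$ and $1-r$ are the marginals of some measure on chains. The set $\mathcal P$ of plans is convex and symmetric, and contains $0$. Plans satisfy $|r|\le1$, and their restrictions are plans.

For a power of two $q\le L$, put
$$W=\frac1q\sum_{s=0}^{q-1}(F^s)^{\mathsf T}E_qF^s,\qquad\mathcal E(b)=\sum_{x,x'}W(x,x')\,|b(x)-b(x')|^2 .$$
The matrix $W$ is symmetric and doubly stochastic, so $\mathcal E(b)=2\langle b,b-Wb\rangle_{\ell^2}$.

**Lemma 3.7 (Acceleration lemma).** *Let $S\geq2$ and $0<\zeta'\le1$ be such that $\mathcal E(b)\geq\zeta'\sum b^2$ whenever $\#\operatorname{supp}b\le S$. Let $0<\alpha\le\beta\le1/2$. Let $\mathcal N$ be a compact convex set of measures on $[0,q]$ which contains a measure with marginals $1+r$ for each $r\in\beta\mathcal P$.*

*Then for each $r\in(\beta-\alpha)\mathcal P$ there is $\mu\in\mathcal N$ with marginals $1+r$ such that*
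$$\mathcal D_\mu(a,b)\geq\frac{c\,(\alpha\zeta')^2}{\log S}\,\|b\|_2^2$$
*for all $a$ and all $b$ with $\#\operatorname{supp}b\le S$. The constant $c>0$ depends only on $D$.*

The proof is in Appendix A. We use the lemma in two cases.

**(a)** *Any $q\geq2$, with $S=q^D/2$ and $\zeta'=1$.* The entries of $W$ are at most $q^{-D}$, so $\langle b,Wb\rangle\le q^{-D}(\sum|b|)^2\le\frac12\sum b^2$.

**(b)** *$q=L$, with $S=\#V/2$ and $\zeta'=\zeta^2/8$.* Let $b$ have zero sum and $\ell^2$ norm $1$, and put $b_s=F^sb$. If $\|b_s-E_Lb_s\|\geq\zeta/2$, then $\|E_Lb_s\|^2\le1-\zeta^2/4$. Otherwise (H1) gives $\|E_Lb_{s+1}\|\le1-\zeta/2$. Grouping the terms in pairs,
$$\langle b,Wb\rangle=\frac1q\sum_s\|E_Lb_s\|^2\le1-\zeta^2/8 .$$
Finally, subtracting the mean from a function supported on at most half of $V$ keeps at least half of its squared norm.

### 3.5 Induction on the scales

**Proposition 3.8.** *Let $i_0\le i\le\sqrt p$, and let $r\in\frac1i\mathcal P$ have length $2^{i^2}$. The set of regular measures with marginals $1+r$ is rich.*

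**Proof.** For $i=i_0$, condition (3.1) is void and light families are empty. Assume the statement for some $i<\sqrt p$.

Call a measure *$(\lambda,A)$-spreading* if
$$\|Pb\|_2^2\le\lambda\|b\|_2^2+A\|b\|_1^2\quad\text{for all }b,\tag{3.4}$$
and the same holds after time reversal. Inequality (3.4) is equivalent to $\mathcal D_\mu(a,b)\geq(1-\lambda)\|b\|_2^2-A\|b\|_1^2$ for all $a,b$. For fixed marginals it is therefore a closed convex condition.

*Acceleration.* Let $q=2^{i^2}$ and $r\in\frac1{i+1}\mathcal P$, and fix a light family on $[0,q]$. Let $\mathcal N$ be the set of regular measures that avoid it. Apply Lemma 3.7 in case (a), with $\beta=1/i$ and $\alpha=1/(i(i+1))$. Do the same in reversed time, and average the two measures.

We obtain $\mu\in\mathcal N$ with marginals $1+r$ such that, in both directions of time, $\mathcal D_\mu(a,b)\geq\phi\|b\|_2^2$ when $\#\operatorname{supp}b\le S=q^D/2$. Here $\phi=c'i^{-6}<1$, with $c'$ depending only on $n$.

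For arbitrary $b$, put $h=2\|b\|_1/S$. The function $(|b|-h)_+$ has at most $S$ points in its support, and its square is at least $b^2-2h|b|$. Hence
$$\mathcal D_\mu(a,b)\geq\mathcal D_\mu\big((|a|-h)_+,(|b|-h)_+\big)\geq\phi\Big(\|b\|_2^2-\frac4S\|b\|_1^2\Big).$$
So $\mu$ is $(\lambda_0,A_0)$-spreading, with $\lambda_0=1-\phi$ and $A_0=8\cdot2^{-Di^2}$.

*Amplification.* The concatenation of two $(\lambda_j,A_j)$-spreading measures is $(\lambda_j^2,2A_j)$-spreading. By (3.3), any gluing of them is $(\lambda_{j+1},A_{j+1})$-spreading, where
$$\lambda_{j+1}=\min\big(\kappa^2\lambda_j^2,\ 1-(2-\kappa)(1-\lambda_j^2)\big),\qquad A_{j+1}=3A_j.\tag{3.5}$$
While $\lambda_j\geq1/2$ we have $1-\lambda_{j+1}\geq1.4(1-\lambda_j)$. Afterwards $\kappa^2\lambda_j\le0.52$ and $\kappa^2\lambda_{j+1}\le(\kappa^2\lambda_j)^2$. So $\lambda_j\le2^{-Di^2}$ after $O(\log i)$ steps. We choose $i_0$ so that $\lambda_{2i}\le2^{-Di^2}$ for all $i\geq i_0$.

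No square lies strictly between $i^2$ and $(i+1)^2$. By Proposition 3.6 and induction on $j\le2i$, the following holds for every $r\in\frac1{i+1}\mathcal P$ of length $2^{i^2+j}$: the regular $(\lambda_j,A_j)$-spreading measures with marginals $1+r$ form a rich set.

*The pointwise bound.* Apply Proposition 3.6 once more, reaching the length $q'=2^{(i+1)^2}$. Use Cauchy–Schwarz at the middle time, and (3.4) for the indicator of a single tile in each half:
$$\mu(x_0=x,\ x_{q'}=y)\le\tfrac94\kappa(\lambda_{2i}+A_{2i})\le21\cdot9^i\,2^{-Di^2}\le\tfrac12\Lambda_{i+1}.$$
This is the missing case of (3.1). ∎

**Proposition 3.9.** *Let $p$ be large and $q=2^{p+4D\sqrt p}$. Every light family on $[0,q]$ is avoided by a regular measure with all marginals equal to $1$ and $P(x,y)\le3/(2\,\#V)$ for all $x,y$.*

**Proof.** Let $\mathcal M(\lambda,A)$ be the set of regular measures with marginals $1$ such that:

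- $\|Pb\|_2^2\le\lambda\|b\|_2^2$ whenever $\sum b=0$;
- every row and column of $P$ has squared $\ell^2$ norm at most $A/\#V$.

This set is compact and convex. Its first condition passes to the transpose of $P$.

Start at length $L$. By Proposition 3.8, Lemma 3.7 applies in case (b), with $\alpha=\beta=p^{-1/2}$, to the regular measures avoiding any given light family. Apply its conclusion to the positive and negative parts of $a-h$ and $b-h$, where $h$ is a median of $b$, and add. This gives $\mathcal D_\mu(a,b)\geq c''p^{-2}\|b\|_2^2$ when $\sum b=0$, with $c''>0$ independent of $p$. Also $P\le\Lambda_{\sqrt p}$ by (3.1). So $\mathcal M(\lambda_0,A_0)$ is rich, with $\lambda_0=1-c''p^{-2}$ and $A_0=N2^{3D\sqrt p}$.

Beyond length $L$, the exceptional case of Proposition 3.6 does not arise. That proposition and (3.3) show that $\mathcal M(\lambda_j,A_j)$ is rich at length $2^jL$, where
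$$\lambda_{j+1}=1-(2-\kappa)(1-\lambda_j^2),\qquad A_{j+1}=\kappa^2\big(1+\lambda_j(A_j-1)\big).$$
After $O(\log p)$ steps, $\lambda_j$ is and remains at most $1/3$, and $A_j$ has grown by a factor $p^{O(1)}$. From then on $A_{j+1}-1\le0.03+0.35(A_j-1)$. Hence $A_j\le1.1$ for $j=4D\sqrt p-1$. One more gluing and Cauchy–Schwarz give $P\le1.1\kappa/\#V$. ∎

### 3.6 Proof of Theorem 3.1

For dyadic intervals $I,I'$ of the same length $q$, let $B(I,I')$ be the set of pairs $(\omega,\omega')$ such that $\mathfrak m(T_x\cap T_{\omega'})\geq q^{-\gamma}$ for some tile $x$ of $\omega$, or the same holds with $\omega,\omega'$ exchanged.

**Lemma 3.10.** *There is $q_0=q_0(n,C_1)$ such that $\deg B(I,I')\le q^{D-6\delta}$ for $q\geq q_0$.*

**Proof.** Fix $\omega$ and a regular measure $\mu$ on $I'$; the other case is symmetric. By (H2), only $O(q^{2+n\gamma})$ tiles $x$ satisfy $\mathfrak m(T_x\cap T_\omega)\geq q^{-\gamma}$. The chains visiting one of them have measure $O(q^{3.1})$.

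Now fix a tile $y$ of $\omega$ and put $s(x)=\mathfrak m(T_x\cap T_y)$. We bound the measure of the chains with $\sum_ts(x_t)\geq q^{-\gamma}$. Let $\lambda_1=q^{-1-\gamma}/8$ and $\lambda_2=q^{\gamma-1}$. The terms below $\lambda_1$ contribute at most $q^{-\gamma}/4$. This leaves two cases.

*The terms that are at least $\lambda_2$ contribute at least $q^{-\gamma}/2$.* By (H2), $\sum_{s(x)\geq\lambda_2}s(x)=O(\lambda_2^{1-n})$. By Markov's inequality this case has measure
$$O(q^{\gamma}\,q\,\lambda_2^{1-n})=O(q^{n-(n-2)\gamma}).$$

*The terms in $[\lambda_1,\lambda_2)$ contribute at least $q^{-\gamma}/4$.* Put $d=q^{1-2\gamma}/8$. The chain visits the set $\{s\geq\lambda_1\}$, which has $O(\lambda_1^{-n})$ tiles, at least $2d$ times. So at least $d^2/4$ pairs of visits are $d$ or more apart in time. By Lemma 3.3 and Markov's inequality this case has measure
$$O\big(d^{-2}q^2\,\lambda_1^{-2n}\,(q/d)^2d^{-D+o(1)}\big)=q^{2+(6n+4)\gamma+o(1)}=O(q^{2.75}).$$

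Summing over $y$, the degree is $O(q^{n+1-\gamma}+q^{3.75})$. Since $n\geq3$, we have $n+1\le D$ and $D\geq4$. So the degree is $O(q^{D-7\delta})$. ∎

**Proof of Theorem 3.1.** Consider the constraints $B(I,I')$ with $|I|=|I'|=2^l\geq2^{l_0}$ and gap $2^l$ or $2^{l+1}$. At most five of each length straddle a given time. If $2^{l_0}\geq q_0$, they form an $\epsilon$-light family with $\epsilon=5\sum_{l\geq l_0}2^{-\delta l}$. Choose $l_0$ so that, in addition,
$$\epsilon\le\epsilon_0,\qquad12m\epsilon<\tfrac12(3\theta/4)^m,\qquad4\sum_{l\geq l_0}2^{-\gamma l}\le\eta/2 .$$
Put $N_0=2^{l_0+1}$.

Let $\mu$ be the measure given by Proposition 3.9 for this family on $[0,q]$. Here $q=L^{1+o(1)}$. All positive powers of $P$ have entries at most $3/(2\,\#V)$. Let $\Pi$ be the matrix with all entries $1/\#V$, and write $P=\frac32\Pi-\frac12\tilde P$. Then $\tilde P$ is doubly stochastic, so $P^2=\frac34\Pi+\frac14\tilde P^2\geq\frac34\Pi$.

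Cut a closed chain of length $2mq$ into $2m$ blocks of length $q$. Give it the mass $\nu$ equal to the product of the $\mu$-masses of its blocks. The lower bound on $P^2$ gives
$$\nu(x_{2jq}\in U_j\text{ for }j=1,\dots,m)\geq(3\theta/4)^m .$$

We discard three sets of chains.

1. *Two adjacent blocks violate a crossing constraint.* Their joint law is at most $\frac3{2\#V}\,\mu*\mu$. By (3.2), applied to a far window of each constraint, each junction costs at most $6\epsilon$. The total is at most $12m\epsilon$.
2. *Two non-adjacent blocks $I,I'$ form a pair in $B(I,I')$.* Their joint law is at most $(\frac3{2\#V})^2\mu\otimes\mu$. By Lemma 3.10 the total is $O(m^2q^{D-6\delta}/\#V)$, which tends to $0$.
3. *The chain meets $Z$.* The total is $O(mqL/\#V)$, which tends to $0$.

For large $p$, some chain meeting every $U_j$ remains.

Fix a time $t$ of this chain, and let $d(t,t')>N_0$. Suppose first that $t,t'$ lie in the same block or in adjacent blocks. Take the largest $l$ for which $\lfloor t/2^l\rfloor$ and $\lfloor t'/2^l\rfloor$ differ by at least $2$. Then $l\geq l_0$ and the difference is $2$ or $3$. So $t\in I$ and $t'\in I'$ for the two windows of a constraint that the chain satisfies. For each $l$, at most four intervals $I'$ arise in this way.

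The other times $t'$ lie in at most $2m$ non-adjacent blocks. The measure in the statement is therefore at most $4\sum_{l\geq l_0}2^{-\gamma l}+2mq^{-\gamma}\le\eta$. ∎

## 4. Dense closed geodesics: proof of Theorem 1.1

### 4.1 Counting the obstructed tiles

We return to the setting of Section 2. Let $\bar x$ be the centre of the tile $x$. Let $T_x\subset M$ be the closed $2\rho$-neighbourhood of the arc $\Gamma_x=\pi\varphi_{[-R,R]}(\bar x)$, and put $\mathfrak m=\rho^{1-n}\,\mathrm{vol}$.

Enlarge $K_0$ so that $d(\pi\varphi_sv,\pi\varphi_s\bar x)\le\rho/2$ whenever $|s|\le2R$ and $v$ lies in a tile $y\sim x$.

**Lemma 4.1.** *For $K\geq K_0$ and $L$ large, (H2) holds with a constant $C_1$ that depends on $K$ but not on $L$.*

**Proof.** The bound on $\mathfrak m(T_x)$ is clear. Let $\Omega$ be the $5\rho$-neighbourhood of $\bigcup_{y\in X}\Gamma_y$. The arcs $\Gamma_y$ are minimizing, so for every ball $B(z,r)$,
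$$\mathrm{vol}(\Omega\cap B(z,r))\le C\,\#X\,\rho^{n-1}r.\tag{4.1}$$

Suppose $\mathfrak m(T_x\cap T_X)\geq\lambda$. In Fermi coordinates along $\Gamma_x$, the set $T_x\cap T_X$ projects to a set of parameters $s$ of measure at least $c\lambda$. For such $s$ and every $v$ in the tile $x$, we have $\pi\varphi_sv\in\Omega$.

Hence each $v\in\varphi_{[0,\tau]}(x)$ spends time at least $c\lambda$ over $\Omega$ during $[-3R,3R]$. The pairs $s<s'$ of such times with $s'-s\geq c\lambda/2$ have measure at least $c^2\lambda^2/8$.

The boxes $\varphi_{[0,\tau]}(x)$ have disjoint interiors and Liouville measure $\tau\sigma^D$. Let $k$ be the number of tiles $x$ as above. Using the invariance of the Liouville measure, and then polar coordinates,
$$k\sigma^D\lambda^2\le C\int_{SM}\int_{c\lambda/2}^{6R}1_\Omega(\pi v)\,1_\Omega(\pi\varphi_rv)\,dr\,dv\le C\iint_{\substack{z,z'\in\Omega\\ d(z,z')\geq c\lambda/2}}\frac{dz\,dz'}{d(z,z')^{n-1}} .$$
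By (4.1) and a dyadic sum, the last integral is at most $C(\#X)^2\rho^{2n-2}\lambda^{2-n}$. Thus $k\le CK^D(\#X)^2\lambda^{-n}$. ∎

### 4.2 Near the periodic orbits

Theorem 3.1 says nothing about strands that are close in time. This is where we use that $g$ is bumpy.

**Lemma 4.2.** *Fix $K$ and $N_0$. For $L$ large there is a set $Z\subset V$, of cardinality bounded independently of $L$, such that every closed chain avoiding $Z$ satisfies*
$$\mathrm{Leb}(\mathrm{Sh}(t,t'))\le\tau/(8N_0)\quad\text{for }0<d(t,t')\le N_0 .$$

**Proof.** Implied constants may depend on $K$ and $N_0$. Suppose a shadow is larger. Then two points of $c_t([\tau,2\tau])$, at distance at least $\tau/(8N_0)$, are within $\rho$ of the strand $c_{t'}$. The direction of the short geodesic through two points is a Lipschitz function of these points away from the diagonal. So there are $s\in[\tau,2\tau]$ and $s'\in[0,\tau_{t'}]$ such that $v=\dot c_t(s)$ is within $O(\sigma)$ of $\pm\dot c_{t'}(s')$.

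At most $N_0$ jumps separate the two strands. Hence $\dot c_{t'}(s')$ is within $O(\sigma)$ of $\varphi_h(v)$ for some $h$ with $\tau\le|h|\le(N_0+1)R$.

The equality $\varphi_h(v)=-v$ never holds, since it would give $\varphi_{h/2}(v)=-\varphi_{h/2}(v)$. By compactness the minus sign is excluded for small $\sigma$. Thus $d(v,\varphi_hv)=O(\sigma)$.

Since $g$ is bumpy, the map $(v,h)\mapsto(v,\varphi_hv)$ is transverse to the diagonal for $h\ne0$. So $v$ is within $O(\sigma)$ of one of the finitely many periodic orbits of period at most $(N_0+2)R$. The same is then true of $\bar x_t$. These orbits cross the cubes transversally at finitely many points, so only boundedly many tiles are that close to them. Let $Z$ be the set of these tiles. ∎

### 4.3 End of the proof

Divide the cubes $Q_j$ into equal dyadic subcubes $U_1,\dots,U_m$, of diameter at most $\varepsilon'$. By Lemma 2.1, every vector is reached from one of them in time less than $R$. By continuous dependence of the flow, we can fix $\varepsilon'$ small and $K\geq K_0$ large, with $C_0/K<\varepsilon$, so that the following holds. If $\|u\|_{C^2}\le C_0/K$, every geodesic of $e^{2u}g$ whose direction passes within $\varepsilon'$ of each $U_j$ is $\varepsilon$-dense.

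If $s\in\mathrm{Sh}(t,t')$, the ball of radius $\rho/2$ around $c_t(s)$ lies in $T_{x_t}\cap T_{x_{t'}}$. Integrating over normal discs gives, for some $c>0$ independent of $L$ and every set $A$ of times,
$$c\,\mathrm{Leb}\Big(\bigcup_{t'\in A}\mathrm{Sh}(t,t')\Big)\le\mathfrak m\Big(T_{x_t}\cap\bigcup_{t'\in A}T_{x_{t'}}\Big).$$

Lemmas 2.2 and 4.1 give (H1) and (H2). Let $N_0$ be given by Theorem 3.1 for $\theta=1/m$ and $\eta=c\tau/4$. Let $Z$ be given by Lemma 4.2. For a large square $p$ we have $\#Z\le L$, and Theorem 3.1 provides a closed chain meeting every $U_j$.

For each $t$, the shadows with $d(t,t')>N_0$ cover a set of measure at most $\tau/4$. Those with $0<d(t,t')\le N_0$ cover at most $\tau/4$ as well. Proposition 2.3 gives $u$ and a closed geodesic of $e^{2u}g$ whose direction passes within $O(\sigma)$ of each $U_j$. This geodesic is $\varepsilon$-dense. ∎

## 5. Consequences

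### 5.1 Proof of Corollary 1.2

We may assume that $g$ is smooth and bumpy. Theorem 1.1 gives smooth metrics $g_k\to g$ in the $C^2$ topology, each with a periodic orbit containing directions $v_{j,k}\to v_j$.

The foot points of the $v_j$ are distinct. Cutting off affine maps in disjoint charts, we obtain diffeomorphisms $h_k\to\mathrm{id}$ in the $C^\infty$ topology that send each direction $v_j$ to $v_{j,k}$. The metrics $h_k^*g_k$ have the required property and converge to $g$ in the $C^2$ topology. ∎

### 5.2 Proof of Theorem 1.3: the genericity argument

Let $\mathcal O_k$ be the set of $C^2$ metrics with a non-degenerate periodic orbit whose open $1/k$-neighbourhood is $SM$. It is open, because such an orbit persists under $C^1$-small changes of the vector field.

To prove density, start from a smooth metric $g$ with a prime $1/(2k)$-dense closed geodesic $c$. Such metrics are dense by Theorem 1.1. Choose a short arc of $c$ that the rest of $c$ does not cross. In Fermi coordinates near it, put $w=\chi\,|y|^2$, where $\chi\geq0$ is a bump function with small support, positive at a point of the arc.

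The curve $c$ remains a geodesic of $e^{2sw}g$. Its index form on periodic normal fields changes by $2s\int\chi|Y|^2$. This form is positive definite on the kernel of the original index form, because non-zero Jacobi fields have isolated zeros. So $c$ is non-degenerate for small $s>0$, and $\mathcal O_k$ is dense.

Put $\mathcal G=\bigcap_k\mathcal O_k$. For $g\in\mathcal G$, any two non-empty open sets of $SM$ are met by one periodic orbit. This gives both assertions. ∎

Corollary 1.4 follows, since $\mathcal G$ is dense and curvature is continuous in the $C^2$ topology.

## A. The acceleration lemma

### A.1 A plan adapted to a function

**Lemma A.1.** *For every $\psi\colon V\to\mathbb R$ there is a plan $r'$ of length $q$ with $r'_0=0$ and*
$$\sum_xr'_q(x)\psi(x)=\frac1{10D}\sum_{x,x'}W(x,x')\,|\psi(x)-\psi(x')| .$$
*It depends only on the signs of the differences $\psi(x)-\psi(x')$.*

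**Proof.** Define a measure $\nu$ as follows. Choose $t\in\{1,\dots,q\}$ and tiles $y_t,y'_t$ with weight $E_q(y_t,y'_t)/q$. From these tiles run two independent Markov chains with matrix $F$ up to time $q$. The pair $(y_q,y'_q)$ has law $W$.

Let $\iota=\operatorname{sign}(\psi(y_q)-\psi(y'_q))$ and $c=1/(5D)$. Put
$$r'_s(x)=c\int\iota\,1[t\le s,\ y_s=x]\,d\nu,\qquad\xi_s(x)=c\int\iota\,1[t=s,\ y_s=x]\,d\nu,$$
$$e_s(x,x')=c\int\iota\,1[t\le s,\ y_s=x,\ y_{s+1}=x']\,d\nu .$$
Exchanging the two chains preserves $\nu$ and reverses $\iota$. This gives the stated identity. It also shows that $\xi_s$ has zero sum on each dyadic subcube of side $q$. Moreover $|\xi_s|\le c/q$ and $|e_s|\le cF$.

It remains to see that $r'$ is a plan. The non-negative matrix $F\pm e_s$ carries the density $1\pm r'_s$ to the density $1\pm(r'_{s+1}-\xi_{s+1})$, which is at least $1-c$.

We then add $\pm\xi_{s+1}$ by moving mass between adjacent tiles. In each subcube, average $\xi_{s+1}$ successively along the $D$ coordinate directions. The difference of two consecutive averages is bounded by $2c/q$ and has zero sum on each line of the corresponding direction. Its partial sums along these lines define transfers of at most $2c$ across each face. Together these transfers have net effect $\xi_{s+1}$.

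Each tile sends out at most $4Dc\le1-c$, so all transfers can be made at once. Thus $1\pm r'_s$ and $1\pm r'_{s+1}$ are the marginals of a measure on chains of length one. Concatenating these measures finishes the proof. ∎

### A.2 A random test function

Let $G$ be a standard Gaussian vector in $\mathbb R^k$, $k\geq2$. Let $\vartheta(v)$ be $\langle G,v\rangle$ truncated to the interval $[-|v|,|v|]$, and put $\Psi(v)=|v|\,\vartheta(v)$.

**Lemma A.2.** *For all $v,w$ we have $|\Psi(v)|\le|v|^2$ and*
$$|\Psi(v)-\Psi(w)|\le(|v|+|w|)\big(|v-w|+|\langle G,v-w\rangle|\big),$$
$$\mathbb E\,|\Psi(v)-\Psi(w)|\geq c\,|v-w|^2,$$
*where $c>0$ is absolute.*

**Proof.** The upper bounds follow from $|\vartheta(v)|\le|v|$ and $|\vartheta(v)-\vartheta(w)|\le|v-w|+|\langle G,v-w\rangle|$.

For the lower bound, restrict to the event that the projection of $G$ on a plane containing $v,w$ has norm at most $1$. There $\Psi(v)-\Psi(w)=\langle G,|v|v-|w|w\rangle$. By rotation invariance, the expectation is at least a constant times $\big||v|v-|w|w\big|$. Finally,
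$$\langle|v|v-|w|w,\ v-w\rangle=\tfrac12(|v|+|w|)\big(|v-w|^2+(|v|-|w|)^2\big)\geq\tfrac12|v-w|^3 .\qquad∎$$

### A.3 Proof of Lemma 3.7

The measures in $\mathcal N$ with marginals $1+r$ form a compact convex set, and the required inequalities are affine in $\mu$. By compactness and the minimax theorem, it suffices to satisfy any one finite convex combination of them. By homogeneity, such a combination is the same inequality for maps $a,b\colon V\to\mathbb R^k$, where each coordinate of $b$ has at most $S$ points in its support. Fix such maps and put $\Sigma=\sum_x|b(x)|^2$.

*Construction of the measure.* For each $G$, apply Lemma A.1 to $\psi=\Psi\circ b$. The plans $r\pm\alpha r'$ belong to $\beta\mathcal P$. Choose $\mu_G^\pm\in\mathcal N$ with marginals $1+r\pm\alpha r'$; only finitely many choices are needed. Put
$$\mu_G=\tfrac12(\mu_G^++\mu_G^-),\qquad\mu=\mathbb E\,\mu_G .$$
These measures belong to $\mathcal N$ and have marginals $1+r$.

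Since $r'_0=0$, the integrals of $\Psi(b(x_q))-\Psi(a(x_0))$ against $\mu_G^+$ and $\mu_G^-$ differ by $2\alpha\sum r'_q\psi$. Lemmas A.1 and A.2 therefore give
$$\mathbb E\int|\Psi(b(x_q))-\Psi(a(x_0))|\,d\mu_G\geq c\,\alpha\,\mathcal E(b)\geq c\,\alpha\zeta'\,\Sigma.\tag{A.1}$$

*Upper bound.* Fix a tile $y$ and put $w=a(y)$. Call $x$ *near* $y$ if $|b(x)-w|<|w|/2$. In that case the coordinates where $b(x)$ is non-zero carry more than $3/4$ of $|w|^2$. Each coordinate is non-zero for at most $S$ tiles. Summing over $x$ shows that at most $4S/3$ tiles are near $y$.

Let $Z_y$ be the maximum of $|\langle G,b(x)-w\rangle|/|b(x)-w|$ over the near tiles with $b(x)\ne w$, and $0$ if there is none. It is a maximum of at most $4S/3$ absolute values of standard Gaussians. Hence $\mathbb E(1+Z_y)^2\le C\log S$.

If $x$ is not near $y$, then $|b(x)|^2+|w|^2\le13|b(x)-w|^2$. So Lemma A.2 gives, for all $x$,
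$$|\Psi(b(x))-\Psi(w)|\le13\,|b(x)-w|^2+3(1+Z_y)\,|w|\,|b(x)-w| .$$

Write $\mathcal D=\mathcal D_\mu(a,b)$. Insert the last inequality in (A.1) and apply Cauchy–Schwarz. The initial marginal of $\mu_G$ is at most $3/2$ for every $G$, so
$$c\,\alpha\zeta'\,\Sigma\le13\,\mathcal D+C\Big(\log S\sum_y|a(y)|^2\Big)^{1/2}\mathcal D^{1/2}.$$
Moreover $\sum|a(y)|^2\le4\mathcal D+6\Sigma$. If $\mathcal D\geq\Sigma$ there is nothing to prove. Otherwise the inequality gives $\mathcal D\geq c(\alpha\zeta')^2\Sigma/\log S$. Since $\Sigma\geq\frac23\|b\|_2^2$, the lemma follows. ∎
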